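\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\title{On moduli of K-stable Fano manifolds over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\CM}{\mathrm{CM}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
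\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We study uniformly K-stable Fano manifolds in all characteristics at once. They form a separated algebraic stack over $\Z$. Every part of finite type has a coarse moduli scheme which is quasi-projective over $\Z$, with no prime inverted. The CM line bundle is ample in each positive characteristic. The main tool is a version of Kawamata's positivity theorem for smooth morphisms, which we prove with Wronskians.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec1}

Let $f:\cX\to Y$ be a smooth projective morphism whose geometric fibers are Fano manifolds of dimension $n$. The base $Y$ is any scheme, so the fibers may have different characteristics. These morphisms form an algebraic stack $\mathcal F_n$, locally of finite type over $\Z$. In any characteristic, we call a Fano manifold $X$ \emph{uniformly K-stable} if its stability threshold $\delta(X,-K_X)$ is greater than one (see Definition \ref{delta}).

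On a substack of finite type, and for $e\gg0$, we put
$$
\lambda_e=-\frac{\det f_*\omega_{\cX/Y}^{-e}}{e\cdot\rank f_*\omega_{\cX/Y}^{-e}} .
$$
The numerator is a polynomial in $e$ of degree at most $n+1$ by \cite[Theorem 4]{KM}. Hence the $\Q$-line bundles $\lambda_e$ lie in a finite-dimensional vector space and converge there. The limit $\lambda_{\CM}$ is the CM line bundle, up to a positive factor.

\begin{thm}[cf.~Theorem \ref{fano}]\label{thm1}
The uniformly K-stable Fano manifolds form an open substack $\mathcal M_n\subset\mathcal F_n$, which is separated over $\Z$ and has finite diagonal. Every locally closed substack $\cU\subset\mathcal M_n$ of finite type has a coarse moduli scheme $M$ which is quasi-projective over $\Z$. Moreover, $\lambda_e$ is ample on $M$ for all $e\gg0$.
\end{thm}

In particular, these manifolds have finite automorphism group schemes. Also, a Fano variety over a discretely valued field has at most one smooth Fano model with uniformly K-stable special fiber.

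\begin{thm}[cf.~Theorem \ref{cm}]\label{thm2}
If $\cU$ lies over $\mathbb F_p$ for some prime $p$, then $\lambda_{\CM}$ is ample on $M$.
\end{thm}

In characteristic zero much more is known. Openness and separatedness are due to Blum--Liu \cite{BL} and Blum--Xu \cite{BX}. Li--Wang--Xu \cite{LWX} treated quasi-projectivity for K\"ahler--Einstein Fano manifolds by analytic methods. The positivity of the CM line bundle and the projectivity of the whole K-moduli space were established in \cite{CP}, \cite{XZ}, and \cite{LXZ}. These works rely on analysis, on Hodge theory, or on the minimal model program. Xu and Zhuang \cite{XZ2} ask whether the K-moduli construction extends to positive characteristic and to the arithmetic setting. Theorems \ref{thm1} and \ref{thm2} extend it for the smooth uniformly K-stable locus. We do not construct a compactification, and we do not prove that $\mathcal M_n$ itself is of finite type.

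The construction is not limited to the anti-canonical polarization.

\begin{thm}[cf.~Theorem \ref{pol}]\label{thm3}
Fix a rational number $c>0$. The polarized manifolds $(X,L)$ such that $K_X+cL$ is ample and $\delta(X,L)>c$ form a separated algebraic stack over $\Z$. Every locally closed substack of finite type has a coarse moduli scheme which is quasi-projective over $\Z$.
\end{thm}

For small $c$, this covers any bounded family with $K_X$ nef. When $K_X$ is semi-ample and the characteristic is zero, that case is Viehweg's theorem \cite{V}.

Our starting point is \cite{FG}. There Fujino and Gongyo apply Kawamata's positivity theorem \cite{Ka} to smooth morphisms over $\mathbb C$, and ask what remains true in characteristic $p$. For smooth morphisms, we prove a substitute for Kawamata's theorem over any Noetherian base.

\begin{thm}[cf.~Theorem \ref{pos}]\label{thm4}
Let $f:\cX\to Y$ be a $\mathbb G_m$-equivariant family of submanifolds of a projective space on which $\mathbb G_m$ acts linearly. Let $\Delta$ be a positive rational multiple of the divisor of a form of positive weight. Assume that $(\cX,\Delta)$ is log canonical on a geometric fiber $X$ and that $K_X+\Delta|_X$ is ample. Then some multiple of $K_{\cX/Y}+\Delta$ is generated along $X$ by global sections of positive weight.
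\end{thm}

The hypothesis is log canonicity and not $F$-purity. This is what lets us use the usual stability threshold at every prime. The proof uses Wronskians formed at $m+1$ infinitely near points. The formula of Musta\c t\u a \cite{Mu} and Zhu \cite{Z} shows that they detect the log canonical threshold as $m\to\infty$. The underlying graded algebra is that of Green and Griffiths \cite{GG}. Determinants of ordinary jet bundles also appear in recent work on non-vanishing (see \cite{Jet}). The idea of deriving GIT stability from a positivity theorem is Viehweg's \cite{V}. The idea of applying a positivity theorem to basis type divisors is due to Codogni and Patakfalvi \cite{CP}.

The paper is arranged as follows. Section \ref{sec2} collects facts on thresholds and on quotients over $\Z$. Section \ref{sec3} constructs the Wronskians, and Section \ref{sec4} proves the positivity theorem. Section \ref{sec5} constructs the moduli spaces. Section \ref{sec6} lists some remaining questions. Section \ref{sec7} is an appendix, where we approximate $\delta$ uniformly by means of the Cartier operator.

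\section{Preliminaries}\label{sec2}

\begin{notation}
A \emph{manifold} is a smooth connected projective variety over an algebraically closed field. A \emph{family} is a smooth projective morphism $f:\cX\to Y$, with $Y$ Noetherian, whose geometric fibers are manifolds of dimension $n\geq1$. We put $K=\omega_{\cX/Y}$ and usually write line bundles additively.

Let $X$ be a smooth variety over an algebraically closed field. We write $A(E)$ for the log discrepancy of a prime divisor $E$ on a normal birational model of $X$. For an ideal $\fa\neq0$ we put $\lct(X,\fa)=\inf_EA(E)/\ord_E\fa$, and we put $\lct(X,0)=0$. The same notation is used for sections of line bundles and for effective $\Q$-divisors.
\end{notation}

\begin{thm}[{\cite{Mu}, \cite[Theorem B and Section 3]{Z}}]\label{jets}
Let $Z\subset X$ be the subscheme defined by $\fa\ne0$, and let $J_i$ denote the $i$-th jet scheme. In any characteristic,
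$$
\lct(X,\fa)=\inf_{i\geq0}\frac{\codim(J_iZ,J_iX)}{i+1}
\quad\text{and}\quad
\lct(X,\fa)\geq\frac1{\max_x\ord_x\fa}.
$$
\end{thm}

In particular, $\lct$ is unchanged by extensions of algebraically closed fields.

\begin{defn}[cf.~\cite{FO}, \cite{BJ}]\label{delta}
Let $L$ be an ample line bundle on a manifold $X$. An \emph{$e$-basis type divisor} is $\frac1{er}\sum_i\operatorname{div}(s_i)$, where $s_1,\dots,s_r$ is a basis of $H^0(X,eL)$. Let $S_e(E)$ be the maximum of $\ord_E$ on such divisors. We put
\begin{gather*}
S(E)=\frac1{L^n}\int_0^\infty\vol(L-xE)\,dx,\\
\delta_e(X,L)=\inf_E\frac{A(E)}{S_e(E)},\qquad
\delta(X,L)=\inf_E\frac{A(E)}{S(E)}.
\end{gather*}
Thus $\delta_e$ is the infimum of the log canonical thresholds of $e$-basis type divisors.
\end{defn}

The next statement is proved in Section \ref{sec7}.

\begin{thm}\label{approx}
Let $L$ be a relatively ample line bundle on a family. There is a constant $C$ such that, for all $e\gg0$, every geometric fiber satisfies $|\delta_e^{-1}-\delta^{-1}|\leq C/e$.
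\end{thm}

Let a split torus $\T$ over $\Z$ act on a Noetherian scheme $H$. The global sections of a linearized vector bundle are graded by the characters of $\T$. If $s$ is homogeneous and $\xi$ is a real cocharacter, then $\wt_\xi s$ denotes the pairing of $\xi$ with the character of $s$.

\begin{defn}
A linearized $\Q$-line bundle $B$ on $H$ is \emph{positive} if the following holds for every $y\in H$ and every $\xi\neq0$. Some positive multiple of $B$ has a homogeneous section $s$ with $s(y)\ne0$ and $\wt_\xi s>0$.
\end{defn}

\begin{rem}\label{compact}
The product of $H$ with the unit sphere of cocharacters is quasi-compact. So finitely many sections $s$ suffice in this definition. We may take them in one degree, and we may require $\wt_\xi s\geq\varepsilon|\xi|$ for a fixed $\varepsilon>0$.

Let $B$ be positive, and let $\mathcal G$ be a globally generated linearized vector bundle. It follows that, for large and divisible $j$ and for every $\xi\neq0$, the bundle $\mathcal G\otimes jB$ is generated by homogeneous sections of positive $\xi$-weight.
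\end{rem}

\begin{lem}\label{git}
Let $G=\mathrm{SL}_r$, with $r\geq2$, act on a scheme $H$ of finite type over $\Z$. Let $B$ be a $G$-linearized line bundle which is positive for the diagonal torus.
\begin{itemize}
\item[(1)] A multiple of $B$ is generated by $G$-invariant sections.
\item[(2)] If $B$ is also ample, then the action is proper, and there is a geometric and categorical quotient $H\to M$. The scheme $M$ is quasi-projective over $\Z$, and a multiple of $B$ descends to an ample line bundle on $M$.
\end{itemize}
\end{lem}

\begin{proof}
Choose finitely many sections of some $jB$ as in Remark \ref{compact}. In case (2), add sections which define an immersion. By \cite[Propositions 2 and 3]{Se}, all of them lie in the image of an equivariant map $W\to H^0(H,jB)$, where $W$ is a $G$-module which is free of finite rank over $\Z$.

Over an algebraically closed field, every one-parameter subgroup of $G$ is conjugate to a diagonal one. So the Hilbert--Mumford criterion \cite[Theorem 2.1]{GIT} shows that $H\to\mathbb P(W)$ sends every geometric point to a properly stable point. By Seshadri's theorem \cite{Ses}, each such point is detected by an invariant form defined over $\Z$. This proves (1).

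In case (2), let $\overline H\subset\mathbb P(W)$ be the closure. By \cite[Theorem 4]{Ses}, its semistable locus has a good quotient $\overline M$ which is projective over $\Z$. A geometric fiber of this quotient which contains a properly stable point is a single orbit. Hence $H$ is the inverse image of an open subscheme $M\subset\overline M$.

It remains to check properness. Let $R$ be a discrete valuation ring with uniformizer $\pi$. Let $y,y'\in H(R)$, and suppose that $hy=y'$ with $h\in G(\operatorname{Frac}R)$. After moving $y$ and $y'$ by $G(R)$, we may assume that $h=\xi(\pi)$ for a diagonal cocharacter $\xi$. Since $h$ identifies the generic fibers of $y^*B$ and $y'^*B$, there is an integer $a$ such that
$$
\ord_\pi s(y')=\ord_\pi s(y)+ja\pm\wt_\xi s
$$
for every $j$ and every homogeneous section $s$ of $jB$. The sign is fixed. If $\xi\neq0$, then positivity at the closed point of $y$ gives $a>0$, and positivity at the closed point of $y'$ gives $a<0$. Thus $\xi=0$.
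\end{proof}

\section{Wronskians}\label{sec3}

Fix positive integers $m$ and $l$. Put $\theta_0=0$ and
$$
\Lambda=\Z\Bigl[\theta_1,\dots,\theta_m,\prod_{0\leq a<a'\leq m}(\theta_a-\theta_{a'})^{-1}\Bigr].
$$
This ring is flat over $\Z$ and has a homomorphism to every algebraically closed field.

Take variables $\zeta_{ij}$ with $1\leq i\leq m$ and $1\leq j\leq n$. We give $\zeta_{ij}$ \emph{degree} $i$, and we call the number of factors of a monomial its \emph{length}. Let $I_l$ be the ideal generated by the monomials of degree at least $l$. Let $\rho$ be the number of monomials $\zeta^\alpha$ of degree less than $l$, and let $\beta$ be the sum of $\sum_i\alpha_{i1}$ over these monomials. The barycenter of the simplex $\sum i\alpha_{ij}\leq l$ has coordinates $l/(i(nm+1))$. Therefore
\begin{equation}\label{kappa}
\lim_{l\to\infty}\frac{\beta}{l\rho}=\kappa_m:=\frac1{nm+1}\sum_{i=1}^m\frac1i .
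\end{equation}

Let $\cX\to Y$ be a smooth morphism of $\Lambda$-schemes of relative dimension $n$. Let $p_0,\dots,p_m$ be the projections from its $(m+1)$-fold fiber product. Choose local \'etale coordinates $z=(z_1,\dots,z_n)$. The Vandermonde matrix is invertible over $\Lambda$, so the equations
$$
p_a^*z_j=p_0^*z_j+\sum_{i=1}^m\theta_a^i\zeta_{ij}\qquad(1\leq a\leq m)
$$
identify the completion along the small diagonal with $\cO_\cX[[\zeta]]$. Here $\cO_\cX$ acts through $p_0$.

For a function $\varphi$, define $d_i\varphi$ and $\partial_i\varphi$ by
$$
\varphi\Bigl(z+\sum_{i=1}^m\theta^i\zeta_i\Bigr)=\sum_{i\geq0}\theta^id_i\varphi,
\qquad
p_a^*\varphi=\varphi+\sum_{i=1}^m\theta_a^i\partial_i\varphi\quad(1\leq a\leq m).
$$
The first formula is a Taylor expansion with Hasse derivatives, where $\theta$ is a variable and $\zeta_i=(\zeta_{ij})_j$. The polynomial $d_i\varphi$ is homogeneous of degree $i$. Substituting $\theta=\theta_a$, we get
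\begin{equation}\label{initial}
\partial_i\varphi\equiv d_i\varphi\pmod{I_{m+1}}\qquad(1\leq i\leq m).
\end{equation}

Let $B$ be a line bundle. A \emph{row} is a tuple $(s_0,\dots,s_m)$ of sections of $B$. After we choose a local frame $b$ of $B$, its \emph{expansion} is $\prod_ap_a^*(s_a/b)\in\cO_\cX[[\zeta]]/I_l$. Given $\rho$ rows, let $W_z$ be the determinant of their expansions in the monomial basis.

\begin{lem}\label{wr}
The expression $W_z\,b^{(m+1)\rho}(dz_1\wedge\dots\wedge dz_n)^\beta$ is independent of $z$ and $b$. It defines a section of $(m+1)\rho B+\beta K$.
\end{lem}

\begin{proof}
A change of frame by a unit $u$ multiplies all expansions by a series with constant term $u^{m+1}$. This multiplies the determinant by $u^{(m+1)\rho}$.

Let $z'$ be another coordinate system, with Jacobian matrix $J$. Then $\zeta'_{ij}=\partial_iz'_j$. By \eqref{initial}, the difference $\zeta_i'-J\zeta_i$ involves only monomials of degree at least $i$ and length at least two. Hence $I_l$ does not depend on the coordinates, and the change of monomial basis is block triangular with respect to length. Its determinant is that of the linear substitution $\zeta_i\mapsto J\zeta_i$. This is a character of $\mathrm{GL}_n$, and diagonal matrices show that it equals $(\det J)^\beta$.
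\end{proof}

We call this section the \emph{Wronskian} of the rows. It is $\cO_Y$-linear in each entry, and it commutes with base change and with isomorphisms. Its value at a closed point $x$ of a geometric fiber depends only on the entries modulo $\mathfrak m_x^l$. At such a point, with residue field $k$, the expansions of rows of germs span $k[[\zeta]]/I_l$. So some Wronskian of germs is nonzero at $x$.

In the next two lemmas, $X$ is a smooth variety of dimension $n$ over an algebraically closed field $k$, and a homomorphism $\Lambda\to k$ is fixed.

\begin{lem}\label{upper}
Take $\rho$ rows of functions on $X$ whose Wronskian is nonzero at the generic point of the center of $E$. Then the sum of $\ord_E$ over all the entries is at most $\beta A(E)$.
\end{lem}

\begin{proof}
At a general point of $E$, choose coordinates $z$ on the birational model with $E=\{z_1=0\}$. Lemma \ref{wr} gives $\ord_EW_z=\beta(A(E)-1)$. The coefficient of $\zeta^\alpha$ in an expansion is a $k$-linear combination of products of Hasse derivatives of the entries. The total order of these derivatives in $z_1$ is $\sum_i\alpha_{i1}$. So $\ord_EW_z$ is at least the sum in the statement minus $\beta$.
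\end{proof}

The next lemma says that this inequality is asymptotically sharp.

\begin{lem}\label{lower}
Let $0<\gamma'<\gamma$. There are $m$ and $l_0$, depending only on $n,\gamma,\gamma'$, with the following property. Suppose that $\lct(X,\fa)\geq\gamma$, that $x\in X(k)$, and that $l\geq l_0$. Then there are $\rho$ rows of germs at $x$ such that
\begin{itemize}
\item[(1)] their Wronskian is nonzero at $x$, and
\item[(2)] each entry lies in a power $\fa^e$ with $0\leq e\leq l$, and the sum of these exponents over all entries is at least $\gamma'\beta$.
\end{itemize}
\end{lem}

\begin{proof}
Put $i_s=\lceil(s+n)/\gamma\rceil$ and $s_0=\lfloor\gamma m\rfloor-n$, so that $i_s\leq m$ for $s\leq s_0$. Since $\sum_{s=1}^{s_0}1/i_s=\gamma\log m+O(1)$, we can choose $m\geq\gamma$ with
\begin{equation}\label{harmonic}
\sum_{s=1}^{s_0}\frac1{i_s}>\gamma'\sum_{i=1}^m\frac1i .
\end{equation}
If $\fa_x=\cO_{X,x}$, take every exponent equal to $l$ and use $\beta\leq l\rho$. So we assume that $x$ lies in the subscheme $Z$ defined by $\fa$. From now on, all coefficients are evaluated at $x$.

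For $i\leq m$, let $\fb_i\subset k[\zeta]$ be the ideal generated by $d_1\varphi,\dots,d_i\varphi$ with $\varphi\in\fa_x$. These are the equations of the fiber of $J_iZ$ over $x$. By Theorem \ref{jets},
$$
\operatorname{ht}\fb_i\geq ni-(n-\gamma)(i+1)\geq\gamma i-n .
$$
Hence $\operatorname{ht}\fb_{i_s}\geq s$. In particular $s_0\leq nm$.

Put $D=m!$. For $s\leq s_0$, let $F_s$ be a general linear combination of the forms $(d_i\varphi)^{D/i}$ with $\varphi\in\fa_x$ and $1\leq i\leq i_s$. These forms have the same zeros as $\fb_{i_s}$. By induction, $(F_1,\dots,F_s)$ has height $s$. We also have $F_s\in\fb_m^{D/i_s}$. Extend this sequence to a system of parameters $F_1,\dots,F_{nm}$ consisting of forms of degree $D$.

The ring $k[\zeta]$ is Cohen--Macaulay, so it is free over $k[F_1,\dots,F_{nm}]$. Let $\{G_\nu\}$ be a homogeneous basis. The Hilbert series shows that its degrees depend only on $n$ and $m$. The $\rho$ elements $G_\nu F^\alpha$ of degree less than $l$ form a basis of $k[\zeta]/I_l$, and
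$$
G_\nu F^\alpha\in\fb_m^{e(\alpha)},\qquad\text{where}\quad e(\alpha)=\sum_{s\leq s_0}\frac{D\alpha_s}{i_s}.
$$
The average of $\alpha_s$ over this basis is $l/(D(nm+1))+O(1)$. By \eqref{kappa} and \eqref{harmonic}, the sum of the $e(\alpha)$ is at least $\gamma'\beta$ for all $l\geq l_0(n,\gamma,\gamma')$.

Let $\mathfrak A\subset k[[\zeta]]$ be the ideal generated by $p_1^*\fa,\dots,p_m^*\fa$. For $\varphi\in\fa_x$ we have $\varphi(x)=0$, and hence $\partial_i\varphi\in\mathfrak A$. By \eqref{initial}, each $G_\nu F^\alpha$ is the term of lowest degree of an element of $\mathfrak A^{e(\alpha)}$. These elements again form a basis modulo $I_l$.

Modulo $I_l$, the ideal $\mathfrak A^e$ is spanned by the expansions of rows $(1,\varphi_1,\dots,\varphi_m)$ with $\varphi_a\in\fa_x^{e_a}$ and $\sum e_a=e$. By multilinearity, we can replace each basis element by one such expansion and keep the determinant nonzero. Finally, every $e_a$ is less than $l$, since otherwise the expansion would vanish.
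\end{proof}

\begin{cor}\label{lsc}
Let $\cX\to Y$ be a family and let $\fa\subset\cO_\cX$ be an ideal. The log canonical threshold of $\fa$ on the geometric fibers is a lower semicontinuous function on $Y$.
\end{cor}

\begin{proof}
Suppose that the threshold on a geometric fiber $X$ is at least $\gamma$, and let $0<\gamma'<\gamma$. Apply Lemma \ref{lower} at a closed point $x\in X$. By multilinearity, we may assume that the entries are sections of the ideals $\fa^e$ on an affine open subset of $\cX$.

The non-vanishing locus of the Wronskian in $\cX\otimes\Lambda$ has open image $U\subset\cX$, and $U$ contains the image of $x$. By Lemma \ref{upper}, we have $A(E)\geq\gamma'\ord_E\fa$ for every divisor $E$ over any geometric fiber whose center meets $U$. Since $\cX\to Y$ is proper, these sets $U$ cover all nearby fibers.
\end{proof}

\section{A positivity theorem for smooth morphisms}\label{sec4}

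In this section a split torus $\T$ acts on a family $f:\cX\to Y$. The line bundle $K$ has its natural linearization. We fix a real cocharacter $\xi$, and \emph{weight} means $\xi$-weight. Global sections are always sections on $\cX$.

\begin{thm}\label{pos}
Let $L$ be a linearized line bundle, let $X$ be a geometric fiber, and let $c>0$ be rational. Assume that
\begin{itemize}
\item[(i)] the global sections of $L$ span a very ample linear system on $X$,
\item[(ii)] $K+cL$ is ample on $X$, and
\item[(iii)] for some $d>0$, there is a homogeneous global section $\sigma$ of $dL$, of weight $dw$, with $\lct(X,\sigma|_X)\geq c/d$.
\end{itemize}
Let $\mu<cw$. Then, for some $j>0$, the homogeneous global sections of $j(K+cL)$ of weight at least $j\mu$ have no common zero on $X$.
\end{thm}

\begin{rem}
Take a family over a projective variety, and pull it back to the $\mathbb G_m$-torsor of an ample line bundle $N$ on the base. Sections of weight $w$ are then sections twisted by $-wN$. Put $\Delta=\frac cd\operatorname{div}\sigma$. The theorem says that $K+\Delta+\varepsilon f^*N$ has no stable base points on $X$ for any rational $\varepsilon>0$. This is the analogy with \cite{Ka}.
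\end{rem}

\begin{proof}[Proof of Theorem \ref{pos}]
We begin with an observation. Take $\rho$ rows of homogeneous global sections of a linearized line bundle. Their Wronskian is a homogeneous section on $\cX\otimes\Lambda$, and its weight is the sum of the weights of the entries. By flat base change, it is a $\Lambda$-linear combination of global sections of the same weight. If the Wronskian is nonzero at a point over $x\in X$, then one of these global sections is nonzero at $x$.

Put $T=1/c$ and $B_t=L+tK$. Choose a rational number $T_1>T$ such that $B_{T_1}$ is ample on $X$. For rational $t\geq0$, let $g(t)\in[-\infty,\infty]$ be the supremum of the numbers $\mu$ with the following property: for some $j>0$ with $jt\in\Z$, the homogeneous global sections of $jB_t$ of weight at least $j\mu$ have no common zero on $X$.

Multiplying sections shows that $g$ is concave, and (i) gives $g(0)>-\infty$. We have to prove that $g(T)\geq w$.

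\begin{claim}\label{cl1}
Let $t\in[0,T_1)$ be rational. Assume that $t=0$, or that $g(t')>-\infty$ for some $t'>t$. Put $\varepsilon_0=1-t/T_1$, and let $\mu<g(t)$. Then there is an integer $a>0$ with the following property. For all large multiples $j$ of $a$, the homogeneous global sections of $jB_t$ of weight at least $j\mu$ span $jB_t\otimes\cO_X/\mathfrak m_x^l$ for all $x\in X$ and all $l\leq j\varepsilon_0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl1}]
If $t>0$, then $B_t$ is a positive combination of $L$ and $B_{t'}$. So in all cases there is a finite set of homogeneous global sections of a multiple of $B_t$ which is very ample on $X$. Multiply these sections by high powers of sections which show that $g(t)>\mu$. We obtain a finite set $W$ of sections of some $aB_t$, of weight at least $a\mu$, which is very ample on $X$. For $i\gg0$, the monomials of degree $i$ in $W$ span $H^0(X,iaB_t)$.

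We may take $a$ as divisible as we like. Since $B_t=\varepsilon_0L+(t/T_1)B_{T_1}$, we may assume that $aB_t|_X$ is the sum of $a\varepsilon_0$ copies of $L|_X$ and a globally generated line bundle. Then $H^0(X,jB_t)$ separates jets of order $j\varepsilon_0$ for every multiple $j$ of $a$.
\end{proof}

We first take $m=1$ and $l=\lfloor\eta j\rfloor$, where $0<\eta\leq\varepsilon_0$. By Claim \ref{cl1}, at each $x\in X$ there is a nonzero Wronskian whose entries are global sections of $jB_t$ of weight at least $j\mu$. Hence
\begin{equation}\label{soft}
g\Bigl(t+\frac{\beta}{2\rho j}\Bigr)\geq\mu,
\qquad\text{and}\qquad
\lim_{j\to\infty}\frac{\beta}{2\rho j}=\frac{\eta}{2n+2}.
\end{equation}
For $\eta=\varepsilon_0$, this step is bounded below as long as $t$ stays away from $T_1$. It follows that $g>-\infty$ on $[0,T_1)$.

If $g$ takes the value $+\infty$ on this interval, then $g(T)=+\infty$ by concavity, and we are done. Otherwise $g$ extends to a continuous concave function on $(0,T_1)$. By \eqref{soft}, its right derivative $g'_+$ is non-negative at rational points.

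\begin{claim}\label{cl2}
For every rational $t\in(0,T)$,
$$
g'_+(t)\geq\frac{g(T)-g(t)}{T-t}+\frac{w-g(T)}{T}.
$$
\end{claim}

\begin{proof}[Proof of Claim \ref{cl2}]
Let $\nu<g(T)$ and put $\mu_1=\frac tT\nu+(1-\frac tT)w$. It suffices to show that
\begin{equation}\label{goal}
g'_+(t)\geq\frac{\mu_1-g(t)}{T-t}.
\end{equation}
Since $g'_+(t)\geq0$, we may assume that $\mu_1>g(t)$.

Choose homogeneous global sections $u$ of some $a_1B_T$, of weight at least $a_1\nu$, with no common zero on $X$. For a sufficiently divisible $b$, the products
$$
\tau=u^{bt/(a_1T)}\,\sigma^{b(1-t/T)/d}
$$
are sections of $bB_t$ of weight at least $b\mu_1$. By (iii), the log canonical threshold of $\tau$ on the open subset $\{u\neq0\}$ of $X$ is at least $\gamma:=1/(b(T-t))$.

We now make several choices, in the following order. Fix $0<\gamma'<\gamma$, and take $m$ from Lemma \ref{lower}. Fix $0<\eta\leq\min\{\varepsilon_0/2,1/(2b)\}$ so small that $\varepsilon:=\eta\kappa_m/(m+1)$ is less than $T_1-t$. Fix $\mu<g(t)$, and take $a$ from Claim \ref{cl1}, divisible by $b$. Finally, let $j$ be a large multiple of $a$, and put $l=\lfloor\eta j\rfloor$.

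Let $x\in X$, and choose $u$ with $u(x)\neq0$. Lemma \ref{lower} gives rows of germs of sections of $jB_t|_X$ whose Wronskian is nonzero at $x$. The entries have the form $\tau^ev$, where $e\leq l$ and $v$ is a germ of a section of $(j-be)B_t$. The exponents add up to at least $\gamma'\beta$.

Round each $e$ down to a multiple of $a/b$, and change $v$ accordingly. The sum of the exponents drops by at most $(m+1)\rho a/b$. Now $j-be$ is a multiple of $a$ and is at least $j/2$. In particular $l\leq(j-be)\varepsilon_0$. By Claim \ref{cl1} and multilinearity, we can replace each $v$ by a homogeneous global section of weight at least $(j-be)\mu$, and keep the Wronskian nonzero at $x$.

The entry $\tau^ev$ then has weight at least $j\mu+be(\mu_1-\mu)$. The Wronskian is a section of $(m+1)\rho j\,B_{t+\varepsilon_j}$, where $\varepsilon_j=\beta/((m+1)\rho j)$. None of these bounds depends on $x$. Thus
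$$
g(t+\varepsilon_j)\geq\mu+(\mu_1-\mu)\Bigl(b\gamma'\varepsilon_j-\frac aj\Bigr).
$$
By \eqref{kappa}, $\varepsilon_j\to\varepsilon$. Letting $j\to\infty$ and then $\mu\to g(t)$, we get
$$
g(t+\varepsilon)-g(t)\geq\varepsilon b\gamma'(\mu_1-g(t)).
$$
Concavity gives $g'_+(t)\geq b\gamma'(\mu_1-g(t))$. Letting $\gamma'\to\gamma$, we obtain \eqref{goal}.
\end{proof}

Let $t$ increase to $T$ in Claim \ref{cl2}. Both $g'_+(t)$ and the difference quotient tend to the left derivative of $g$ at $T$. This derivative is finite because $T<T_1$. Hence $w-g(T)\leq0$.
\end{proof}

\section{Moduli spaces}\label{sec5}

\begin{lem}\label{open}
In a polarized family, $\delta$ is a lower semicontinuous function on the base.
\end{lem}

\begin{proof}
Let $e\gg0$, and let $P\to Y$ be the bundle of complete flags $V_1\subset\dots\subset V_r=f_*(eL)$. On $\cX\times_YP$, let $\fb$ be the product of the base ideals of the $V_i$. On each geometric fiber we have $\ord_E\fb\leq erS_e(E)$. Equality holds if the flag refines the filtration by $\ord_E$. So $\delta_e/(er)$ is the infimum of $\lct(\fb)$ over all flags.

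By Corollary \ref{lsc}, $\lct(\fb)$ is lower semicontinuous on $P$. On each fiber of $P\to Y$ it therefore attains its minimum at a closed point. Since $P\to Y$ is proper, $\delta_e$ is a well-defined lower semicontinuous function on $Y$. We conclude by Theorem \ref{approx}.
\end{proof}

Let $\mathcal P_n$ be the algebraic stack over $\Z$ of polarized manifolds of dimension $n$. A polarization is an ample section of the relative Picard scheme. For rational $c>0$, let $\mathcal P_{n,c}$ be the locus where $K_X+cL$ is ample and $\delta(X,L)>c$. It is an open substack by Lemma \ref{open}.

\begin{thm}\label{pol}
The stack $\mathcal P_{n,c}$ is separated over $\Z$ and has finite diagonal. Every locally closed substack $\cU$ of finite type has a coarse moduli scheme $M$ which is quasi-projective over $\Z$.
\end{thm}

\begin{proof}
Separatedness can be tested on open substacks of finite type. So it is enough to treat $\cU$, which we may assume to be connected. By Lemma \ref{open} and Theorem \ref{approx}, there is $c'>c$ such that $\delta_e\geq c'$ on $\cU$ for all $e\gg0$. Fix such an $e$ for which $eL$ is very ample without higher cohomology on all members of $\cU$. Put $r=h^0(eL)$.

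Let $H$ parametrize the objects of $\cU$ together with an embedding into $\mathbb P^{r-1}$ by the complete linear system $|eL|$. Then $\cU=[H/\mathrm{PGL}_r]$. The relative Picard scheme is separated, and its geometric fibers have finite $e$-torsion. Hence $H$ is separated and quasi-finite over the Hilbert scheme of $\mathbb P^{r-1}$. In particular, it is a scheme.

Let $f:\cX\to H$ be the universal family. The group $\mathrm{SL}_r$ acts on it, and $\cO(1)$ is linearized. The coordinates $s_1,\dots,s_r$ are homogeneous for the diagonal torus.

\begin{claim}\label{cl3}
The $\Q$-line bundle $K+\frac ce\cO(1)$ is positive on $\cX$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl3}]
Let $\xi\neq0$. The weights of $s_1,\dots,s_r$ add up to zero, and some $s_i$ has positive weight. So $\sigma=(s_1\cdots s_r)^as_i$ has positive weight for every $a>0$. Its degree is $d=ar+1$, and it divides $(s_1\cdots s_r)^{a+1}$. On each geometric fiber $X$, the $s_i$ form a basis of $H^0(X,eL)$. Therefore
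$$
\lct(X,\sigma|_X)\geq\frac{c'}{er(a+1)}\geq\frac{c}{ed}
$$
for $a\gg0$. Now apply Theorem \ref{pos} to $\cO(1)$ and $c/e$.
\end{proof}

\begin{claim}\label{cl4}
Put $B=a(K+\frac ce\cO(1))+\cO(1)$, where $a$ is large and divisible. For $j\gg0$, the line bundle $\det f_*(jB)$ is positive and ample on $H$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl4}]
By Claim \ref{cl3} and Remark \ref{compact}, there is a finite set $W$ of homogeneous sections of $B-\cO(1)$ with the following property. For every $\xi\neq0$, the subset $W_\xi$ of sections of weight greater than $\max_i|\wt_\xi s_i|$ has no common zero.

The products $us_i$ with $u\in W_\xi$ have positive weight, and they embed $\cX$ in a projective space over $H$. There are only finitely many subsets $W_\xi$. So, for $j\gg0$ and every $\xi\ne0$, the vector bundle $f_*(jB)$ is generated by monomials of positive weight. Exterior products of these monomials show that $\det f_*(jB)$ is positive.

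The monomials of degree $j$ in all the $us_i$ with $u\in W$ define a morphism from $H$ to a Grassmannian. The Pl\"ucker line bundle pulls back to $\det f_*(jB)$. For $j\gg0$, the image of a geometric point determines the corresponding fiber as a subscheme of $\mathbb P^{|W|-1}\times\mathbb P^{r-1}$, and hence as a subscheme of $\mathbb P^{r-1}$. Thus the morphism is quasi-finite. It is quasi-affine by Zariski's main theorem, so $\det f_*(jB)$ is ample.
\end{proof}

By Lemma \ref{git}, $\mathrm{SL}_r$ acts properly on $H$, with a quasi-projective geometric and categorical quotient $M$. The same is true for $\mathrm{PGL}_r$, since $\mathrm{SL}_r\to\mathrm{PGL}_r$ is finite and faithfully flat. So $M$ is the coarse moduli scheme of $\cU$. The diagonal of $\cU$ is proper and affine, and hence finite.
\end{proof}

\begin{rem}\label{cone}
The scheme $M$ does not depend on $e$. We call a class in $\Pic(\cU)_\Q$ \emph{ample} if a positive multiple is the pull-back of an ample line bundle on $M$. By Lemma \ref{git}, a class which is ample and positive on $H$ is ample in this sense. By Remark \ref{compact} and Claim \ref{cl4}, every class is a difference of two such classes, and so comes from $M$. Therefore the ample classes form an open convex cone in each finite-dimensional subspace of $\Pic(\cU)_\Q$.
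\end{rem}

\begin{thm}[Fano manifolds]\label{fano}
The locus $\mathcal M_n\subset\mathcal F_n$ where $\delta>1$ is open and separated, and it has finite diagonal. Every locally closed substack $\cU\subset\mathcal M_n$ of finite type has a coarse moduli scheme which is quasi-projective over $\Z$. On it, $\lambda_e$ is ample for all $e\gg0$.
\end{thm}

\begin{proof}
The polarization $L=-K$ makes $\mathcal F_n$ a closed substack of $\mathcal P_n$. By Lemma \ref{open}, $\mathcal M_n$ is open, and $\cU\subset\mathcal P_{n,c}$ for some rational $c\in(1,2)$. In view of Theorem \ref{pol}, only the last assertion needs a proof. We may assume that $\cU$ is connected, and we keep the notation above.

The bundle $f_*\cO(1)$ has equivariantly trivial determinant. Hence, as linearized $\Q$-line bundles,
\begin{equation}\label{taut}
\cO(1)=e(-K+f^*\lambda_e).
\end{equation}
Put $b=ac+e$. The line bundle in Claim \ref{cl4} is $B=-(b-a)K+bf^*\lambda_e$. So $\det f_*(jB)$ is a positive multiple of
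$$
\lambda_e-\Bigl(1-\frac ab\Bigr)\lambda_{j(b-a)} .
$$
For large $a$ we have $0<1-a/b<1/2$.

Start from $e_0=e$ and repeat this argument. We obtain integers $e_0<e_1<\cdots$ and rational numbers $0<\varepsilon_i<1/2$ such that each $N_i=\lambda_{e_i}-\varepsilon_i\lambda_{e_{i+1}}$ is ample. Then
$$
\lambda_e=\bigl(N_0+\varepsilon_0\cdots\varepsilon_s\lambda_{e_{s+1}}\bigr)+\sum_{i=1}^s\varepsilon_0\cdots\varepsilon_{i-1}N_i .
$$
The $\lambda_{e_s}$ form a bounded sequence in a finite-dimensional space. By Remark \ref{cone}, the term in parentheses is ample for $s\gg0$. Thus $\lambda_e$ is ample.
\end{proof}

So far, $\lambda_{\CM}$ is only a limit of ample classes. To go further, we use the trace of Frobenius, as in Patakfalvi's work on semi-positivity \cite{Pa}.

\begin{thm}\label{cm}
In Theorem \ref{fano}, assume that $\cU$ lies over $\mathbb F_p$. Then $\lambda_{\CM}$ is ample.
\end{thm}

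\begin{proof}
We may assume that $\cU$ is connected. Put $\cE_j=f_*(-jK)$, and let $F$ be the absolute Frobenius of $\cU$. The trace of the relative Frobenius gives a map $\cE_{p(j+1)-1}\to F^*\cE_j$. By Serre vanishing, we can fix $e$ such that this map is surjective for all $j\geq e$ and $\lambda_e$ is ample. Iterating, we get surjections
\begin{equation}\label{trace}
\cE_{q(e+1)-1}\longrightarrow(F^k)^*\cE_e\qquad(q=p^k).
\end{equation}

Let $e'\gg0$, and let $H$ be the scheme constructed above with $e'$ in place of $e$. By Claim \ref{cl3}, \eqref{taut}, and Lemma \ref{git} (1), there is $a>0$ such that
$$
-aK+f^*N,\qquad\text{where}\quad N=\frac{ac}{c-1}\lambda_{e'},
$$
is a line bundle generated by invariant sections. These sections define a finite morphism from $\cX$ to a projective space over $H$. Hence $\bigoplus_{j\geq0}\cE_j\otimes\lfloor j/a\rfloor N$ is a finite module over the $\cO_H$-algebra which they generate. So there is one linearized vector bundle $\mathcal G$ such that, for every $j\gg0$, the bundle $\cE_j\otimes\lfloor j/a\rfloor N$ is an equivariant quotient of a direct sum of copies of $\mathcal G$.

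Put $j=q(e+1)-1$ and $r_e=\rank\cE_e$. By \eqref{trace}, for $q\gg0$ the line bundle
$$
D_q=\det\bigl((F^k)^*\cE_e\otimes\lfloor j/a\rfloor N\bigr)
$$
is an equivariant quotient of a direct sum of copies of $\mathcal G^{\otimes r_e}$. Let $N'$ be a large and divisible multiple of the determinant in Claim \ref{cl4}. By Remark \ref{compact}, we can choose $N'$ independently of $q$ so that $D_q+N'$ is ample and positive on $H$. It is therefore an ample class on $\cU$.

All these classes lie in the span of the $\lambda_j$. Dividing by $qr_e$ and letting $q\to\infty$, we see that
$$
\frac{(e+1)c}{c-1}\lambda_{e'}-e\lambda_e
$$
lies in the closure of the ample cone of this span. Letting $e'\to\infty$, we may replace $\lambda_{e'}$ by $\lambda_{\CM}$. Adding the ample class $e\lambda_e$ finishes the proof.
\end{proof}

We return to smooth morphisms between projective varieties. For the corresponding results in characteristic zero, see \cite{CP} and \cite{LXZ}.

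\begin{cor}\label{smooth}
Let $f:X\to Y$ be a smooth morphism of projective varieties over an algebraically closed field of characteristic $p>0$. Assume that the fibers are uniformly K-stable Fano manifolds of dimension $n$. Then $\lambda_{\CM}$ is semi-ample on $Y$. If $Y$ is a smooth curve and $X_y$ is a fiber, then
$$
(-K_X)^{n+1}\leq(n+1)\deg(-K_Y)\,(-K_{X_y})^n .
$$
Equality holds if and only if all closed fibers are isomorphic.
\end{cor}

\begin{proof}
By Theorem \ref{cm}, $\lambda_{\CM}$ is the pull-back of an ample class by the moduli map. On a curve, its degree is a positive multiple of $-(-K_{X/Y})^{n+1}$ by the Riemann--Roch theorem. This degree is zero exactly when the moduli map is constant.
\end{proof}

\section{Comments and Questions}\label{sec6}

Three questions are not answered here.

\begin{enumerate}
\item[(F)] Is $\mathcal M_n$ of finite type over $\Z$?
\end{enumerate}
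This is a boundedness question for Fano manifolds. Whenever the answer is yes, Theorem \ref{fano} applies with $\cU=\mathcal M_n$.

\begin{enumerate}
\item[(CM)] Is $\lambda_{\CM}$ ample on $M$ over $\Z$?
\end{enumerate}
It is a limit of ample classes by Theorem \ref{fano}. It is ample in each characteristic by Theorem \ref{cm} and \cite{LXZ}. Since $M$ need not be proper over $\Z$, these facts do not formally settle the question.

\begin{enumerate}
\item[(S)] For which singular Fano varieties do the results hold?
\end{enumerate}
Our Wronskians are defined only on the smooth locus, and Theorem \ref{jets} also requires smoothness. The strict inequality $\delta>1$ is used in Claim \ref{cl3}. So the present method does not reach the singular or the strictly semistable points of the K-moduli space.

\section{Appendix}\label{sec7}

We prove Theorem \ref{approx}. In characteristic zero, uniform approximations of $\delta$ were obtained with multiplier ideals in \cite{BJ} and \cite{BL}. We use Okounkov bodies as they do, but we replace multiplier ideals by the Cartier operator.

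\begin{proof}[Proof of Theorem \ref{approx}]
The letter $C$ and the symbol $O$ refer to constants which depend only on the family. Choose $b$ such that, on every geometric fiber, $jL$ is very ample for $j\geq b$ and $bL\pm K$ are globally generated. Fix a geometric fiber $X$ and a divisor $E$ over $X$, and put $A=A(E)$. It is enough to show that
\begin{equation}\label{est}
|S_e(E)-S(E)|\leq CA/e .
\end{equation}

A nonzero section $s$ of $jL$ has multiplicity at most $jb^{n-1}L^n$ at each point. Let $\tau$ be the supremum of the numbers $\ord_E(s)/j$. By Theorem \ref{jets}, $S(E)\leq\tau\leq CA$.

Fix coordinates $z$ centered at a closed point $o\in X$. Let $\nu(s)\in\mathbb N^n$ be the least exponent in the Taylor expansion of $s$, for the graded lexicographic order. For $0<x<\tau$, put
$$
V_j^x=\{s\in H^0(X,jL)\mid\ord_Es\geq jx\}.
$$
Let $\Gamma^x$ be the semigroup of pairs $(j,\nu(s))$ with $0\neq s\in V_j^x$. Let $\Delta^x$ be the closed convex hull of the points $\nu(s)/j$. It lies in a simplex which depends only on the family.

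There is a nonzero section $s_0$ of some $j_0L$ with $\ord_Es_0>j_0x$. Multiplying a high power of $s_0$ by sections of $bL$ and $(b+1)L$, we see that $\Gamma^x$ generates $\Z^{n+1}$. Hence $\vol(L-xE)=n!\vol\Delta^x$ (see \cite[Section 2.1]{LM} or \cite{KK}).

By convexity, the numbers of lattice points in $e\Delta^x$ and in its interior are both $e^n\vol\Delta^x+O(e^{n-1})$. We clearly have
\begin{equation}\label{above}
\dim V_e^x\leq\#(e\Delta^x\cap\Z^n).
\end{equation}
We claim that
\begin{equation}\label{below}
\dim\{s\in H^0((e+b)L)\mid\ord_Es\geq ex-2A\}\geq\#(\operatorname{int}(e\Delta^x)\cap\Z^n).
\end{equation}

Choose finitely many sections $s_i\in V^x_{j_i}$ whose pairs $(j_i,\nu(s_i))$ generate the group $\Z^{n+1}$. We also require that the cone spanned by these pairs contains $(e,\alpha)$ in its interior, for each interior lattice point $\alpha$ of $e\Delta^x$. By Khovanskii's theorem (see \cite[Section 1]{KK}), the semigroup which they generate contains all lattice points of a translate of this cone. Put $\mathbf 1=(1,\dots,1)$. For each such $\alpha$ and every $q\gg0$, we thus find a monomial $s\in V^x_{qe-b}$ in the $s_i$ with $\nu(s)=q\alpha-\mathbf 1$.

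Suppose first that the characteristic is $p>0$, and let $q$ be a power of $p$. Take $\omega_0\in H^0(K+bL)$ with $\omega_0(o)\neq0$. Consider the iterated Cartier operator
$$
\mathcal C:H^0(K+qeL)\longrightarrow H^0(K+eL).
$$
It sends $z^{q\gamma-\mathbf 1}dz$ to $z^{\gamma-\mathbf 1}dz$, and it kills all other monomials. So $\nu(\mathcal C(s\omega_0))=\alpha-\mathbf 1$. The same local formula at a general point of $E$ gives
$$
\ord_E\mathcal C(s\omega_0)+A\geq\frac{\ord_E(s\omega_0)+A}{q}\geq\frac{(qe-b)x}{q}\geq ex-A
$$
for large $q$. As $\alpha$ varies, the sections $\mathcal C(s\omega_0)$ are linearly independent. Multiplying them by a nonzero section of $bL-K$ gives \eqref{below}.

In characteristic zero, keep $e$, $x$, and $E$ fixed. Spread out $X$, $L$, $o$, $z$, the $s_i$, the two auxiliary sections, and a smooth model containing the generic point of $E$, over a finitely generated $\Z$-algebra. At a general closed point, the quantities $\nu(s_i)$, $\ord_Es_i$, and $A$ are unchanged. So is the left side of \eqref{below}, by generic freeness. The preceding paragraph uses only these data, so \eqref{below} holds in characteristic zero as well.

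Finally, put
$$
\Sigma_e=\int_0^\infty\dim\{s\in H^0(eL)\mid\ord_Es\geq y\}\,dy=e\,h^0(eL)\,S_e(E).
$$
Integrating \eqref{above} and \eqref{below} over $0<x<\tau$, we obtain
$$
\Sigma_e\leq\frac{L^n}{n!}e^{n+1}S(E)+Ce^nA,
\qquad
\Sigma_{e+b}\geq\frac{L^n}{n!}e^{n+1}S(E)-Ce^nA .
$$
Since $h^0(eL)=L^ne^n/n!+O(e^{n-1})$ and $S(E)\leq CA$, this proves \eqref{est}.
\end{proof}

\end{document}
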